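\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\tr}[2]{\mathrm{tr}_{#1}{#2}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\KE}{\omega_{\mathrm{KE}}}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title{The Chern-Ricci flow through blow-downs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Chern-Ricci flow on a compact complex surface, started at any Hermitian metric, continues canonically through blow-downs of $(-1)$-curves for as long as its class contains a positive current, and is continuous in the Gromov-Hausdorff topology. For Gauduchon initial data, it either reaches a minimal surface and exists for all time, or its volume tends to zero. This proves a conjecture of Tosatti-Weinkove, with one necessary correction: the metrics may be unbounded near the blown-down points. We also treat blow-downs to points in any dimension, and prove convergence to the K\"ahler-Einstein metric on all surfaces of general type.
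\end{abstract}

\maketitle

\section{Introduction}

Let $\omega_0$ be a Hermitian metric on a compact connected complex manifold $M$ of dimension $n\ge 2$. The \emph{Chern-Ricci flow}, which goes back to Gill \cite{G} and Tosatti-Weinkove \cite{TW1}, is the equation
\begin{equation}\label{crf}
\frac{\de}{\de t}\omega=-\Ric(\omega),\qquad \omega|_{t=0}=\omega_0,
\end{equation}
where $\Ric(\omega)=-\ddbar\log\omega^n$. A solution differs from
$$\alpha_t=\omega_0-t\Ric(\omega_0)$$
by $\ddbar$ of a function, and this is the only obstruction to smooth existence \cite[Theorem 1.2]{TW1}:

\begin{theorem}[Tosatti-Weinkove]\label{theorem:tw}
The maximal smooth solution of \eqref{crf} is defined on $[0,T)$, where
$$T=\sup\{t\ge0\ |\ \alpha_t+\ddbar u>0\textrm{ for some }u\in C^\infty(M)\}.$$
\end{theorem}

Allowing singular potentials gives a time $T_*\ge T$,
$$T_*=\sup\{t\ge 0\ |\ \alpha_t+\ddbar u\ge0\textrm{ for some quasi-psh function }u\}.$$
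The flow cannot go past $T_*$ even as a family of positive currents. Our main result is that on a surface it always reaches $T_*$.

Suppose that $n=2$, that $\omega_0$ is Gauduchon ($\de\db\omega_0=0$), and that the volume stays positive as $t\to T<\infty$. Then finitely many disjoint $(-1)$-curves have area tending to zero \cite{TW1}; let $\pi:M\to N$ blow them down. It was conjectured in \cite[Sections 1 and 6]{TW1} that the flow converges to $N$ in the Gromov-Hausdorff sense, restarts uniquely on $N$, and repeats this until it reaches a minimal surface or collapses. For K\"ahler metrics this is a theorem of Song-Weinkove \cite{SW1,SW2}, building on the weak flow of Song-Tian \cite{ST}.

In the Gauduchon case, smooth convergence away from the curves was proved in \cite{TW2}; see Dang \cite{Da1,Da2} for extensions. Gromov-Hausdorff convergence as $t\to T^-$ was proved in \cite{TW2} under the hypothesis
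$$(*)\qquad \alpha_T+\ddbar f=\pi^*\beta\quad\textrm{for a smooth function $f$ and a smooth form $\beta$ on $N$.}$$
Under the same hypothesis, Nie \cite{N} and T\^o \cite{To} continued the flow on $N$, and T\^o proved Gromov-Hausdorff convergence as $t\to T^+$. Condition $(*)$ forces $d\omega_0$ to vanish at all points of the curves, and it fails in general \cite{TW2}. The problem of removing it is raised in \cite[Section 5]{TW3}.

To state our results, consider times $0=T_0<T_1<\dots<T_{k+1}\le\infty$, with $k\ge 0$, and maps of compact complex manifolds
\begin{equation}\label{seq}
M=M_0\to M_1\to\dots\to M_k,
\end{equation}
each of which is the blow-up of its target at finitely many distinct points. Let $\pi_j:M\to M_j$ be the composition, $Z_j\subset M$ its exceptional divisor, and $S_j$ the finite set $\pi_j(Z_j)$. We identify $M\setminus Z_j$ with $M_j\setminus S_j$. Write $j(t)=j$ for $t\in[T_j,T_{j+1})$, and put
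$$U=\{(x,t)\in M\times[0,T_{k+1})\ |\ x\notin Z_{j(t)}\}.$$
Fix smooth volume forms $\Omega_j$ on $M_j$. The \emph{potential} of a solution of \eqref{crf} on $U$ is
$$\psi(x,t)=\int_0^t\log\frac{\omega(s)^n}{\pi_{j(s)}^*\Omega_{j(s)}}(x)\,ds.$$

\begin{defn}\label{def}
The flow \emph{performs canonical surgical contractions} along \eqref{seq} on $[0,T_{k+1})$ if \eqref{crf} has a smooth solution $\omega(t)$ on $U$ such that, for every $\tau<T_{k+1}$:
\begin{enumerate}
\item[(i)] For $t\in[T_j,T_{j+1})$, the distance function of $\omega(t)$ on $M_j\setminus S_j$ extends to a metric $d_t$ on $M_j$ inducing the manifold topology. Thus $(M_j,d_t)$ is the metric completion.
\item[(ii)] Pulled back to $M\times M$, the functions $d_t$ are continuous in $t$ in the uniform norm, and $d_t\le Cd_0^{\gamma}$ for $t\le\tau$, with $C,\gamma>0$ depending on $\tau$. In particular $t\mapsto(M_{j(t)},d_t)$ is Gromov-Hausdorff continuous, including at the times $T_j$.
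\item[(iii)] The potential $\psi$ is bounded for $t\le\tau$. Any smooth solution $\omega'$ of \eqref{crf} on $U\cap\{t<\tau\}$ has potential $\psi'\le\psi$, and equals $\omega$ if $\psi'$ is bounded.
\end{enumerate}
\end{defn}

We prove the following, with no assumption on the initial metric.

\begin{theorem}\label{theorem:main}
Let $\omega_0$ be any Hermitian metric on a compact complex surface $M$. Then there is a sequence \eqref{seq}, with $T_{k+1}=T_*$, along which the Chern-Ricci flow performs canonical surgical contractions on $[0,T_*)$. Moreover:
\begin{enumerate}
\item[(a)] $T=T_1=\min\left(T_*,\ \inf_E\frac{1}{2\pi}\int_E\omega_0\right)$, where $E$ ranges over the $(-1)$-curves of $M$.
\item[(b)] If $T_*=\infty$ then $M_k$ is minimal. This is the case whenever $M$ has nonnegative Kodaira dimension.
\item[(c)] If $T_*<\infty$ and $\omega_0$ is Gauduchon, then the volume of $\omega(t)$ tends to zero as $t\to T_*$.
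\end{enumerate}
\end{theorem}

Part (a) extends the description of $T$ in \cite[Theorem 1.3]{TW1} to metrics which need not be Gauduchon.

Definition \ref{def} differs from its K\"ahler model in that $\omega(t)$ is not required to be smooth at the points of $S_j$. When $(*)$ holds, uniqueness shows that our solution is the smooth one of \cite{N,To} for $t$ slightly larger than $T$. In general smoothness is impossible, because the flow preserves $d\omega$:

\begin{theorem}\label{theorem:torsion}
In Theorem \ref{theorem:main}, suppose that $T<T_*$. Let $E$ be a curve contracted at time $T$ to a point $p\in M_1$, and let $z$ be coordinates centered at $p$.
\begin{enumerate}
\item[(a)] If $d\omega_0$ is nonzero at some point of $E$, then $\omega(t)$ does not extend continuously to $p$ for any $t\in[T_1,T_2)$.
\item[(b)] There are arbitrarily $C^\infty$-small perturbations of $\omega_0$, changing neither $\de\db\omega_0$, nor $T$, nor the curves contracted at time $T$, for which
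$$\limsup_{z\to0}|z|\,|\omega(t)|_{\mathrm{Eucl}}>0\quad\textrm{for all }t\in[T_1,T_2).$$
\end{enumerate}
\end{theorem}

So the conjecture is false if the continuation is required to be smooth on $N$, and the rest of it is true.

Our estimates hold in all dimensions. They give the following improvement of \cite[Theorem 1.6]{TW1} and of its sequel in \cite{To}. Those results assume that $\alpha_T+\ddbar f$ is the pull-back of a Hermitian metric on $N$, which implies both hypotheses below.

\begin{theorem}\label{theorem:blowdown}
Let $M\to N$ be the blow-up of a compact complex manifold at finitely many points, with exceptional divisor $E=\bigcup E_i$, $E_i\cong\mathbb{P}^{n-1}$. Suppose that $T<\infty$, that $\int_{E_i}\alpha_T\wedge\omega_{\mathrm{FS}}^{n-2}=0$ for all $i$, and that $\alpha_T-\ve R_h>0$ for some $\ve>0$, where $R_h$ is the curvature of some Hermitian metric on $\mathcal{O}(E)$. Then the flow performs a canonical surgical contraction along $M\to N$ at $T_1=T$, on $[0,T_2)$ for some $T_2>T$.
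\end{theorem}

Finally, on surfaces of general type we can follow the flow to infinite time.

\begin{theorem}\label{theorem:gt}
In Theorem \ref{theorem:main}, let $M$ be of general type, and let $(X,\KE)$ be its canonical model with its orbifold K\"ahler-Einstein metric. As $t\to\infty$, the metrics $\omega(t)/t$ converge to $\KE$ smoothly on compact sets away from the curves contracted by $M\to X$, and $(M_k,d_t/\sqrt t)\to(X,\KE)$ in the Gromov-Hausdorff sense.
\end{theorem}

For minimal $M$, the smooth convergence is due to Gill \cite{G2}, and the Gromov-Hausdorff convergence was recently proved by Sun \cite{Su} using Green's functions. We do not study the limit at $T_*$ when $T_*<\infty$, nor blow-downs with centers of positive dimension.

The proofs in \cite{TW2,To} compare $\omega(t)$ with a smooth metric on $N$, which requires $(*)$. We prove instead that the potentials are uniformly H\"older continuous. The starting point is that the limiting form is dominated by $\ddbar$ of a H\"older continuous function near the exceptional divisor. This allows us to compare the potential with its translates on $N$, in the spirit of \cite{BT}. An argument of Y. Li \cite{Li} then converts H\"older bounds on potentials into distance bounds. One step interpolates between a polynomial bound on the metric and a modulus of continuity in time; Jian-Song \cite{JS} use such an interpolation for the K\"ahler-Ricci flow.

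\section{Preliminaries}\label{section:prelim}

In this section we fix notation and construct barrier functions. The letters $C,c,\gamma$ denote positive constants which may change from line to line. H\"older norms on $M$ are taken with respect to $\omega_0$. We write $\square=\frac{\de}{\de t}-\Delta$, where $\Delta u=\tr{\omega}{\ddbar u}$ for the evolving metric $\omega$. A real $(1,1)$ form $\theta$, closed or not, is \emph{big} if $\theta+\ddbar u\ge c\omega_0$ for some quasi-psh $u$. By convexity, $\alpha_t$ is big exactly when $t<T_*$.

Fix a sequence \eqref{seq}. Each $Z_j$ has simple normal crossings. Let $s_j$ be a defining section of $Z_j$, choose a metric with $|s_j|\le1$, and put $L_j=1-\log|s_j|^2$ (with $|s_0|=1$). In coordinates $z$ centered at a point of $S_j$, there is $m>0$ with
\begin{equation}\label{loj}
c|s_j|^m\le|z|\le C|s_j|,\qquad \omega_0\le C|z|^{-m}\omega_{\mathrm{Eucl}}.
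\end{equation}

We may take $\Omega_0=\omega_0^n$ and scale the $\Omega_j$ so that the functions $g_j=\log(\pi_j^*\Omega_j/\Omega_0)$ satisfy $0=g_0\ge g_1\ge\dots\ge g_k$. They are quasi-psh, $e^{g_j}$ is smooth, and $g_j\ge-CL_j$. Define
$$\theta_t=\omega_0-\int_0^t\pi_{j(s)}^*\Ric(\Omega_{j(s)})\,ds,\qquad G_t=\int_0^tg_{j(s)}\,ds.$$
The forms $\theta_t$ are smooth on $M$ and piecewise affine in $t$. The current $\alpha_t+\ddbar G_t-\theta_t$ is positive and supported on $Z_{j(t)}$. For a solution of \eqref{crf} on $U$, with potential $\psi$ and with $\vp=\psi+G$, we have
$$\omega=\theta_t+\ddbar\psi=\alpha_t+\ddbar\vp,\qquad\dot\vp=\log\frac{\omega^n}{\Omega_0}.$$

We call the sequence \emph{admissible} if:
\begin{enumerate}
\item[(A)] For each $j$ there is $f_j\in C^\infty(M)$ such that $\theta_{T_j}+\ddbar f_j$ pulls back to zero on each component of $Z_j$.
\item[(B)] For each $t\in[T_j,T_{j+1})$ there is $\chi\in C^\infty(M\setminus Z_j)$ with $-CL_j\le\chi\le C$ and $\theta_t+\ddbar\chi\ge c\omega_0$ on $M\setminus Z_j$.
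\end{enumerate}
Note that (A) remains true with $\theta_t$ in place of $\theta_{T_j}$, for $t\in[T_j,T_{j+1})$. In (B), given $l\ge j$, we may add a small multiple of $\log|s_l|^2$ to arrange $-CL_l\le\chi\le C-cL_l$. We then say that $\chi$ has \emph{poles along} $Z_l$.

Sections \ref{section:flow}--\ref{section:dist} prove the following.

\begin{theorem}\label{theorem:adm}
The Chern-Ricci flow performs canonical surgical contractions along every admissible sequence.
\end{theorem}

The next lemma is our substitute for $(*)$. For a single blow-up, one can think of $\Phi$ as a small power of $|z|$.

\begin{lemma}\label{lemma:Phi}
Fix $j\ge1$. There is a neighborhood $W$ of $Z_j$ and a H\"older continuous function $\Phi$ on $W$, smooth off $Z_j$, such that on $W\setminus Z_j$
$$0\le\Phi\le C|s_j|^\gamma,\qquad 0<\ddbar\Phi\le C|s_j|^{-2}\omega_0,\qquad(\ddbar\Phi)^n\ge c\,\Omega_0.$$
If a smooth real $(1,1)$ form $\beta$ on $M$ pulls back to zero on each component of $Z_j$, then $\pm\beta\le C_\beta\ddbar\Phi$ on $W\setminus Z_j$.
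\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_r$ be the logarithms of the squared norms of defining sections of the components of $Z_j$. Iterating the standard construction of a metric on a blow-up \cite[p.~187]{GH}, we find $a_i>0$ and a smooth function $f$ such that $\pi_j^*\omega_{M_j}+\ddbar(f+\sum a_i\ell_i)\ge c\omega_0$ off $Z_j$, where $\omega_{M_j}$ is a Hermitian metric on $M_j$. Adding a multiple of $|z|^2$ near each point of $S_j$ gives a function $\rho_0$, equal to $\sum a_i\ell_i$ plus a smooth function, with $\ddbar\rho_0\ge c\omega_0$ on some $W\setminus Z_j$. The same inequality holds for $\rho_i=\rho_0+\eta\ell_i$ if $\eta>0$ is small. For small $\mu>0$ put
$$\Phi=\sum_{i=0}^re^{\mu\rho_i},\qquad\omega_{\log}=\omega_0+\sum_{i=1}^r\sqrt{-1}\,\de\ell_i\wedge\db\ell_i.$$
We have $\ddbar e^{\mu\rho_i}=e^{\mu\rho_i}(\mu\ddbar\rho_i+\mu^2\sqrt{-1}\de\rho_i\wedge\db\rho_i)$ and $\eta\,\de\ell_i=\de\rho_i-\de\rho_0$. If $\mu$ is so small that $e^{\mu\rho_i}\ge c|s_j|^{1/n}$ for all $i$, it follows that
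$$c|s_j|^{1/n}\omega_{\log}\le\ddbar\Phi\le C\omega_{\log}.$$
Locally $Z_j=\{x_1\cdots x_q=0\}$, and $\omega_{\log}$ is equivalent to the metric for which $x_1\de_1,\dots,x_q\de_q,\de_{q+1},\dots,\de_n$ is a unitary frame. Hence $\omega_{\log}\le C|s_j|^{-2}\omega_0$ and $\omega_{\log}^n\ge c|s_j|^{-2}\Omega_0$, which gives the first assertions.

These vector fields are tangent to each component of $Z_j$. So the coefficients of $\beta$ in this frame are smooth functions vanishing on $Z_j$, and are $O(|x_1\cdots x_q|)$. Thus $\pm\beta\le C|s_j|\omega_{\log}\le C\ddbar\Phi$.
\end{proof}

\begin{lemma}\label{lemma:b}
Let $t\in[T_j,T_{j+1})$ and assume (A).
\begin{enumerate}
\item[(i)] Every $\theta_t$-psh function on $M\setminus Z_j$ extends to a $\theta_t$-psh function on $M$.
\item[(ii)] If (B) holds at $t$, there is $b\in C^0(M)\cap C^\infty(M\setminus Z_j)$ with $\theta_t+\ddbar b>0$ and $(\theta_t+\ddbar b)^n\ge c\,\Omega_0$ on $M\setminus Z_j$. For every $\ve>0$ there is a smooth $u$ with $\theta_t+\ve\omega_0+\ddbar u>0$.
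\end{enumerate}
\end{lemma}

\begin{proof}
Choose $C_1$ with $\pm(\theta_t+\ddbar f_j)\le C_1\ddbar\Phi$. If $u$ is $\theta_t$-psh off $Z_j$, then $u-f_j+C_1\Phi$ is psh on a punctured ball around each point of $S_j$. Since $n\ge2$, it extends across the center. Hence $u$ is bounded above, and (i) follows.

For (ii), take $\chi$ with poles along $Z_j$. Let $b$ be the regularized maximum of $\chi$ and $f_j+(C_1+1)\Phi-C_2$, where $C_2$ is so large that $b=\chi$ near $\de W$, and put $b=\chi$ outside $W$. Near $Z_j$, $b$ equals the second function. At each point $\theta_t+\ddbar b$ dominates a convex combination of $c\omega_0$ and $\ddbar\Phi$, so the volume bound follows from the concavity of $\det^{1/n}$. The last assertion is Richberg's smoothing theorem \cite{Ri} applied to $b$.
\end{proof}

\section{Construction of the flow}\label{section:flow}

In this section we construct the solution on $U$ for an admissible sequence, and prove (iii) of Definition \ref{def}. We first record the second order computation, which uses a device of Phong-Sturm \cite{PS} as in \cite{TW1}.

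\begin{lemma}\label{lemma:c2}
Let $\omega(t)$ be Hermitian metrics on an open subset of $M$ with $\frac{\de}{\de t}\omega\le-\Ric(\omega)+C_0\omega_0$ and $d\omega=\lambda\,d\omega_0$ for a constant $\lambda\in[1,2]$. For a smooth function $u\ge1$ and a constant $A\ge1$, put
$$Q=\log\tr{\omega_0}{\omega}-Au+\frac1u.$$
At a point where $\de Q=0$ and $\tr{\omega_0}{\omega}\ge(A+1)u^{3/2}$, we have
$$\square Q\le C_1\tr{\omega}{\omega_0}-(A+u^{-2})\,\square u,$$
where $C_1$ depends only on $\omega_0$ and $C_0$.
\end{lemma}

\begin{proof}
The pointwise calculation of \cite[Proposition 3.1]{TW1}, with reference metric $\omega_0$, gives
$$\square\log\tr{\omega_0}{\omega}\le C\,\frac{|\de\log\tr{\omega_0}{\omega}|_\omega\,(\tr{\omega}{\omega_0})^{1/2}}{\tr{\omega_0}{\omega}}+C\tr{\omega}{\omega_0}$$
wherever $\tr{\omega_0}{\omega}\ge1$. (The term $C_0\omega_0$ contributes at most $nC_0/\tr{\omega_0}{\omega}\le C\tr{\omega}{\omega_0}$.) At our point $\de\log\tr{\omega_0}{\omega}=(A+u^{-2})\de u$, so the first term is at most
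$$\frac{|\de u|^2_\omega}{u^3}+\frac{C(A+1)^2u^3}{(\tr{\omega_0}{\omega})^2}\tr{\omega}{\omega_0}\le\frac{|\de u|^2_\omega}{u^3}+C\tr{\omega}{\omega_0}.$$
Now use $\square(u^{-1})=-u^{-2}\square u-2u^{-3}|\de u|_\omega^2$.
\end{proof}

For $\ve\in(0,1)$ put $g_j^\ve=\log(e^{g_j}+\ve)$. These functions are smooth and decreasing in $j$, and they satisfy $g_j\le g_j^\ve\le\log2$ and $\ddbar g_j^\ve\ge-C\omega_0$. Consider
\begin{equation}\label{approx}
\dot\psi=\log\frac{\omega^n}{\Omega_0}-g^\ve_{j(t)},\qquad\omega=\theta_t+\ve\omega_0+\ddbar\psi>0,\qquad\psi|_{t=0}=0.
\end{equation}
Let $I_j=[T_j,T_{j+1}]\cap[0,T_{k+1})$. On $I_j$ this is the twisted flow
$$\frac{\de}{\de t}\omega=-\Ric(\omega)+\big(\dot\theta_t+\Ric(\Omega_0)-\ddbar g_j^\ve\big).$$
By the twisted version of Theorem \ref{theorem:tw} \cite[Theorem C]{To}, such a flow exists as long as its class, here that of $\theta_t+\ve\omega_0$, contains a Hermitian metric. By Lemma \ref{lemma:b}(ii), we can therefore solve \eqref{approx} smoothly on $I_0,I_1,\dots,I_k$ in turn. At the times $T_j$ the metric is continuous, and $\dot\psi$ jumps upwards. Lemma \ref{lemma:c2} applies on each $I_j$ with $C_0$ independent of $\ve$.

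\begin{lemma}\label{lemma:est}
Fix $\tau<T_{k+1}$ and let $l=j(\tau)$. For $t\in I_j\cap[0,\tau]$, with constants independent of $\ve$:
\begin{enumerate}
\item[(i)] $|\psi|\le C$.
\item[(ii)] $\dot\psi\ge-CL_l$.
\item[(iii)] $\ddot\psi\le n/(t-T_j)$.
\item[(iv)] $\log\tr{\omega_0}{\omega}\le A\big(\psi+n(t-T_j)-(t-T_j)\dot\psi\big)+CL_j$.
\end{enumerate}
The constants in (iv) do not depend on $\tau$.
\end{lemma}

\begin{proof}
(i) Let $\omega_G$ be a metric with $\de\db\omega_G^{n-1}=0$. We have $\dot\psi\le n\tr{\omega_G}{\omega}+C-g_k$, and $\int\omega\wedge\omega_G^{n-1}=\int(\theta_t+\ve\omega_0)\wedge\omega_G^{n-1}$ is bounded. As $g_k$ is integrable, $\int\psi\,\omega_G^n\le C$. Since $\psi$ is $C\omega_0$-psh, this gives $\psi\le C$.

Take the functions $b$ of Lemma \ref{lemma:b} at the times $T_0,\dots,T_l,\tau$, and interpolate them affinely to get $b_t$. Then $|b_t|+|\dot b_t|\le C$ and $(\theta_t+\ddbar b_t)^n\ge c\,\Omega_0$ off $Z_l$. Let $\eta>0$ be so small that $\ve\omega_0+\eta\ddbar\log|s_l|^2\ge0$. If
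$$\psi-b_t-\eta\log|s_l|^2+C't$$
has a minimum at a positive time, then there $\omega\ge\theta_t+\ddbar b_t$, and so $\dot\psi\ge-C$. This is impossible for $C'$ large. Letting $\eta\to0$ gives $\psi\ge-C$.

(ii) In the same way, interpolate functions from (B) with poles along $Z_l$. We obtain $\chi_t$ with $-CL_l\le\chi_t\le C-cL_l$, $|\dot\chi_t|\le CL_l$ and $\theta_t+\ddbar\chi_t\ge c\omega_0$. For $H=\delta\dot\psi+\psi-\chi_t$, with $\delta>0$ small and fixed,
\[\begin{split}
\square H&=\dot\psi-\dot\chi_t-n+\tr{\omega}{(\theta_t+\ve\omega_0+\ddbar\chi_t+\delta\dot\theta_t)}\\
&\ge\dot\psi-CL_l+ce^{-\dot\psi/n},
\end{split}\]
by the arithmetic-geometric means inequality. If the minimum of $H$ over $I_j\cap[0,\tau]$ occurs at a time $t>T_j$, then at that point $-\dot\psi\le n\log L_l+C$, and so $H\ge-\delta n\log L_l+cL_l-C\ge-C'$. Also $H$ is bounded below at $t=0$ and jumps upwards at each $T_j$. By induction $H\ge-C$, and (ii) follows.

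(iii) On $I_j$ we have $\square\ddot\psi=-|\dot\omega|_\omega^2\le-\ddot\psi^2/n$. Apply the maximum principle.

(iv) We use a quantity familiar from the K\"ahler-Ricci flow \cite{TZ,Z}. Let $\chi$ be given by (B) at time $T_j$, with poles along $Z_j$, and put
$$u=\psi+n(t-T_j)-(t-T_j)\dot\psi-\chi+C_2,$$
where $C_2$ is chosen so that $u\ge1+cL_j$ at $t=T_j$. Then
$$\square u=\tr{\omega}{(\theta_{T_j}+\ve\omega_0+\ddbar\chi)}\ge c\tr{\omega}{\omega_0}.$$
Since $u\to+\infty$ along $Z_j$, we get $u\ge1$ on $I_j$. By induction on $j$, using (i) and (ii) with $\tau=T_j$, we have $\log\tr{\omega_0}{\omega}\le CL_j$ at $t=T_j$. So for $A$ large, the function $Q$ of Lemma \ref{lemma:c2} is bounded above at $t=T_j$, and it tends to $-\infty$ along $Z_j$. Take also $Ac>C_1$. At a maximum with $t>T_j$, the lemma then forces $\tr{\omega_0}{\omega}<(A+1)u^{3/2}$, whence $Q\le C$. This proves (iv).
\end{proof}

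We now let $\ve\to0$. By Lemma \ref{lemma:est}, the metrics are uniformly equivalent to $\omega_0$ on compact subsets of $U$. The function $\vp=\psi+\int_0^tg^\ve_{j(s)}ds$ solves
$$\dot\vp=\log\frac{(\alpha_t^\ve+\ddbar\vp)^n}{\Omega_0},\qquad\alpha_t^\ve=\theta_t+\ve\omega_0-\ddbar\int_0^tg^\ve_{j(s)}\,ds.$$
On compact subsets of $U$, the forms $\alpha_t^\ve$ and all their space derivatives are uniformly Lipschitz in $t$, and converge to those of $\alpha_t$. The function $\dot\vp$ is continuous across the times $T_j$, and $\square\dot\vp=\tr{\omega}{\dot\alpha_t^\ve}$ is locally bounded. The Krylov-Safonov estimate gives a local H\"older bound for $\dot\vp$. The local Evans-Krylov estimate of \cite{TWWY} on each time slice gives a $C^{2,\gamma}$ bound in space, and by interpolation $\omega$ is H\"older in time as well. Schauder estimates then bound all space derivatives. Near $t=0$ no estimate is needed, since the metrics are the rescalings $(1+\ve)\omega(t/(1+\ve))$ of the smooth solution of \eqref{crf}.

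A subsequence therefore converges on $U$ to a solution of $\dot\vp=\log((\alpha_t+\ddbar\vp)^n/\Omega_0)$. The limit is smooth in space, hence also in time by the equation. From now on $\omega,\vp,\psi$ denote this solution. It satisfies Lemma \ref{lemma:est} for $t\in[T_j,T_{j+1})\cap[0,\tau]$.

\begin{lemma}\label{lemma:unique}
Property (iii) of Definition \ref{def} holds. Moreover $\omega(t)^n\le C\Omega_0$ for $t\le\tau$.
\end{lemma}

\begin{proof}
Let $\omega'$ be a smooth solution on $U\cap\{t<\tau\}$, with potential $\psi'$ and $\vp'=\psi'+G$. By Lemma \ref{lemma:b}(i), $\psi'_t$ extends to a $C\omega_0$-psh function on $M$. Its supremum is thus controlled by its supremum on a fixed closed ball disjoint from $Z_k$. So $\psi'$ is bounded above on compact time intervals.

For $\lambda>1$ put $\vp'_\lambda(t)=\lambda^{-1}\vp'(\lambda t)-nt\log\lambda$. Then
$$\alpha_t+\ddbar\vp'_\lambda=\frac{\omega'(\lambda t)}{\lambda}+\Big(1-\frac1\lambda\Big)\omega_0,\qquad\dot\vp'_\lambda=\log\frac{(\omega'(\lambda t)/\lambda)^n}{\Omega_0}.$$
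Since $g_j$ decreases in $j$, we have $\lambda^{-1}G_{\lambda t}\le G_t$. As $\psi$ is bounded below, $\vp'_\lambda-\vp$ is bounded above on compact subintervals of $[0,\tau/\lambda)$. For small $\eta>0$, consider
$$\vp'_\lambda-\vp+\eta\log|s_k|^2-\eta t.$$
At a maximum with $t>0$ we would have $\omega(t)\ge\omega'(\lambda t)/\lambda$, hence $\dot\vp\ge\dot\vp'_\lambda$, a contradiction. Letting $\eta\to0$ gives $\vp'_\lambda\le\vp$, and letting $\lambda\to1$ gives $\vp'\le\vp$. If $\psi'$ is bounded we may exchange the two solutions.

Finally take $\omega'=\omega$ and differentiate $\vp_\lambda\le\vp$ at $\lambda=1$. This gives $t\dot\vp\le\vp+nt$. Since $\vp\le\psi\le C$ and the flow is smooth on $M$ near $t=0$, we get $\dot\vp\le C$.
\end{proof}

\section{H\"older estimates for the potential}\label{section:holder}

In this section we show that the potentials are uniformly H\"older continuous on $M$, up to and through the singular times. The first lemma says that polynomial blow-up of the metric at isolated points of $M_j$ does not destroy H\"older continuity.

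\begin{lemma}\label{lemma:transl}
Fix $j$ and constants $C_0,K$. Let $\theta$ be a smooth form on $M$ with $|\theta|_{\omega_0}\le C_0$ and $\pm\theta\le C_0\ddbar\Phi$ on $W\setminus Z_j$. Let $\omega=\theta+\ddbar\psi$ be a Hermitian metric on $M\setminus Z_j$ with
$$|\psi|\le C_0,\qquad\omega^n\le C_0\Omega_0,\qquad\tr{\omega_0}{\omega}\le\Lambda e^{KL_j},$$
for some $\Lambda\ge1$. Then $\|\psi\|_{C^\gamma(M)}\le C\Lambda$, with $C$ and $\gamma$ independent of $\Lambda$. Moreover, on a ball in $M_j$ around each point of $S_j$, there is a H\"older continuous psh function $v$ with $\omega\le\ddbar v$ off the center.
\end{lemma}

\begin{proof}
Away from $Z_j$, the bounds on $\psi$ and on its $\omega_0$-Laplacian give $|\nabla\psi|\le C\Lambda$. So we work in a small coordinate ball $B$ centered at a point of $S_j$. After multiplying $\Phi$ by a constant, we may assume that $\pm\theta\le\ddbar\Phi$ and $\omega^n\le(\ddbar\Phi)^n$. Then $v=\psi+\Phi$ is bounded and satisfies
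\begin{equation}\label{vbounds}
0<\omega\le\ddbar v\le\omega+2\ddbar\Phi\quad\textrm{on }B\setminus\{0\}.
\end{equation}
By \eqref{loj} and Lemma \ref{lemma:Phi}, the Euclidean Laplacian of $v$ is bounded by $\Lambda$ times a negative power of $|z|$. The interior gradient estimate on balls of radius $|z|/2$ gives $|\nabla v|\le C\Lambda|z|^{-K'}$ on a smaller ball, for some $K'\ge1$.

Let $h\in\mathbb{C}^n$ be small and $\rho=|h|^{1/(2K')}\ge2|h|$. For $|z|\ge\rho$ we have
\begin{equation}\label{outside}
v(z+h)-v(z)\le C\Lambda|h|^{1/2}.
\end{equation}
On $\{|z|\le\rho\}\setminus\{0,-h\}$ consider, for $\eta>0$,
$$F(z)=v(z+h)-v(z)+4\Phi(z)+\eta\log|z|^2+\eta\log|z+h|^2.$$
It tends to $-\infty$ at $0$ and $-h$. At an interior maximum we would have $\ddbar v\ge4\ddbar\Phi$, since $v(\cdot+h)$ and the logarithms are psh. By \eqref{vbounds} this gives $\omega\ge2\ddbar\Phi$, contradicting the volume bound. So the maximum occurs on $|z|=\rho$, where \eqref{outside} holds and $\Phi\le C\rho^\gamma$. Letting $\eta\to0$, we obtain
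$$v(z+h)-v(z)\le C\Lambda|h|^{1/2}+C\rho^\gamma\quad\textrm{for }|z|\le\rho.$$
Hence $v$ is H\"older continuous near $0$, with norm at most $C\Lambda$. Since $\pi_j$ is Lipschitz and $\Phi$ is H\"older on $W$, the estimate for $\psi=v-\Phi$ follows.
\end{proof}

\begin{lemma}\label{lemma:mean}
Let $s$ define a simple normal crossings divisor, with $|s|\le1$. Let $u$ be $C_0\omega_0$-psh on $M$, let $\|w\|_{C^\gamma}\le C_0$, and let $0<a\le1/2$. If $u\le w+C_0a(1-\log|s|^2)$, then $u\le w+Ca|\log a|$.
\end{lemma}

\begin{proof}
The average of $1-\log|s|^2$ over a small coordinate ball of radius $r$ is at most $C|\log r|$. The sub-mean value inequality gives $u\le w+Cr^\gamma+Ca|\log r|$. Take $r=ca^{1/\gamma}$.
\end{proof}

\begin{proposition}\label{prop:holder}
For each $\tau<T_{k+1}$ there are $C,\gamma$ with $\|\psi_t\|_{C^\gamma(M)}\le C$ for all $t\in[0,\tau]$.
\end{proposition}

\begin{proof}
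For $t\in[T_j,T_{j+1})$ we will apply Lemma \ref{lemma:transl} to $\theta_t+\ddbar f_j$ and $\psi_t-f_j$. By Lemmas \ref{lemma:Phi}, \ref{lemma:est}(i) and \ref{lemma:unique}, all its hypotheses except the trace bound hold uniformly for $t\le\tau$. On a compact subinterval of $[T_j,T_{j+1})$, Lemma \ref{lemma:est}, with $l=j$, gives $\log\tr{\omega_0}{\omega}\le CL_j$. So the proposition holds on such subintervals, and in particular at each $T_j$.

It remains to consider $t=T'-a$, where $T'=T_{j+1}\le\tau$ and $a>0$ is small. For such $t$, Lemma \ref{lemma:est}(iii) gives $\ddot\psi\le C$. Together with the bound on $\psi$, this gives $\dot\psi\le C$. With Lemma \ref{lemma:est}(ii) we get
$$-Ca\le\psi_t-\psi_{T'}\le CaL_{j+1}.$$
Since $\psi_{T'}$ is H\"older continuous, Lemma \ref{lemma:mean} improves this to
\begin{equation}\label{time}
|\psi_t-\psi_{T'}|\le Ca|\log a|.
\end{equation}
Next, $\ddot\psi\le C$ implies $\psi_{T'}\le\psi_t+a\dot\psi_t+Ca^2$, so that $-\dot\psi_t\le C|\log a|$. This holds off $Z_{j+1}$, and by continuity off $Z_j$. Lemma \ref{lemma:est}(iv) now gives
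$$\tr{\omega_0}{\omega(t)}\le a^{-K}e^{KL_j}$$
for a uniform $K\ge1$. By Lemma \ref{lemma:transl} and \eqref{time}, for points $x,y$ at $\omega_0$-distance $d\le1$,
$$|\psi_t(x)-\psi_t(y)|\le C\min\big(a^{-K}d^\gamma,\ d^\gamma+a^{1/2}\big).$$
Use the first bound if $a^K\ge d^{\gamma/2}$ and the second otherwise. In both cases the right side is at most $Cd^{\gamma/(4K)}$.
\end{proof}

\section{Gromov-Hausdorff continuity}\label{section:dist}

In this section we finish the proof of Theorem \ref{theorem:adm} and deduce Theorem \ref{theorem:blowdown}. The first lemma is the argument of Y. Li \cite[Section 4]{Li}, which does not require $\omega$ to be closed.

\begin{lemma}\label{lemma:li}
Let $B$ be the unit ball in $\mathbb{C}^n$, $V\subset B$ a proper analytic subset, and $\omega$ a Hermitian metric on $B\setminus V$. Suppose $\omega\le\ddbar v$, where $v$ is psh on $B$, smooth off $V$, and $\|v\|_{C^\gamma}\le C_0$. Then $d_\omega(x,y)\le C|x-y|^{\gamma/2}$ for $x,y\in\frac12B\setminus V$, with $C=C(n,\gamma,C_0)$.
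\end{lemma}

\begin{proof}
Integrating by parts against a cutoff function shows that the Laplacian of $v$ has mass at most $Cr^{2n-2+\gamma}$ on any ball $B_r$ with $B_{2r}\subset B$. The function $f=\min(d_\omega(x,\cdot),R)$ is locally Lipschitz off $V$, and $|\nabla f|^2\le C\tr{\omega_{\mathrm{Eucl}}}{\omega}$ almost everywhere. Since $V$ has real codimension at least two, $f\in W^{1,2}_{\mathrm{loc}}(B)$, and $\int_{B_r}|\nabla f|^2\le Cr^{2n-2+\gamma}$. Apply Morrey's lemma and let $R\to\infty$.
\end{proof}

\begin{lemma}\label{lemma:conv}
Let $Y\subset M$ be a divisor and $(X,d_\infty)$ a metric space. Let $q:M\to X$ be a continuous surjection, with $S=q(Y)$ finite, which maps $M\setminus Y$ homeomorphically onto $X\setminus S$. Suppose that on $M\setminus Y$, $q^*d_\infty$ is the distance function of a Hermitian metric $\omega_\infty$. Let $\omega_i$ be Hermitian metrics on $M\setminus Y_i$, for divisors $Y_i\subset Y$, whose distance functions $d_i$ extend to an equicontinuous family on $M\times M$. If $\omega_i\to\omega_\infty$ locally uniformly on $M\setminus Y$, then $d_i\to q^*d_\infty$ uniformly.
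\end{lemma}

\begin{proof}
By equicontinuity it suffices to prove convergence at $x,y\in M\setminus Y$. An almost minimizing path for $\omega_\infty$ shows that $\limsup d_i(x,y)\le d_\infty(x,y)$.

For the reverse inequality, choose disjoint closed neighborhoods of the points of $S$, each of diameter less than $\eta$. Outside their preimages, $\omega_\infty\le(1+\eta)^2\omega_i$ for $i$ large. Given a path from $x$ to $y$ in $M\setminus Y_i$, delete the portion between its first entry into one of these sets and its last exit from that set, and repeat with the rest of the path. Each set is used at most once, so $d_\infty(x,y)\le(1+\eta)d_i(x,y)+\eta\,\#S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:adm}]
It remains to check (i) and (ii) of Definition \ref{def}. In coordinate balls of $M$ we have $\omega(t)\le\ddbar(\psi_t+C|x|^2)$. Proposition \ref{prop:holder} and Lemma \ref{lemma:li} give $d_t\le Cd_0^{\gamma}$ for $t\le\tau$.

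Fix $t\in[T_j,T_{j+1})$. Applying Lemma \ref{lemma:li} to the function $v$ of Lemma \ref{lemma:transl}, we see that $d_t$ extends to a continuous pseudometric on $M_j$. Given $x\ne y$ in $M_j$, choose a closed spherical shell around $x$ which avoids $S_j$ and separates $x$ from $y$. On this shell $\omega(t)$ is a smooth metric, so $d_t(x,y)>0$. Since $M_j$ is compact, $d_t$ induces its topology. This proves (i).

If $t_i\to t$, then for large $i$ we have $Z_{j(t_i)}\subset Z_j$, and $\omega(t_i)\to\omega(t)$ locally uniformly off $Z_j$. Lemma \ref{lemma:conv} with $q=\pi_j$ gives $d_{t_i}\to d_t$ uniformly on $M\times M$. All these spaces are quotients of $M$, so Gromov-Hausdorff convergence follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:blowdown}]
We check admissibility, with $k=1$ and $T_1=T$. Condition (B) holds for $t<T$ by the definition of $T$. It holds at $T$, and hence slightly beyond, with $\chi=\ve\log|s_1|_h^2$.

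For (A), note that the positive forms $\omega(t)|_{E_i}=(\alpha_t+\ddbar\vp_t)|_{E_i}$ have mass tending to zero as $t\to T$. After normalizing the suprema of $\vp_t|_{E_i}$, a subsequence converges in $L^1$ to a function $f$ with $\alpha_T|_{E_i}+\ddbar f=0$. By elliptic regularity $f$ is smooth, and we extend it to $M$.
\end{proof}

\section{Surgeries on complex surfaces}\label{section:surfaces}

In this section $n=2$, and we prove Theorems \ref{theorem:main} and \ref{theorem:torsion}. For a real $(1,1)$ form $\theta$ and an irreducible curve $\Gamma$, write $\theta\cdot\Gamma=\int_\Gamma\theta$. This is unchanged when $\ddbar f$ is added to $\theta$. The next lemma follows the gluing method of \cite{DP,CT}; see also \cite{Da2}. We give the proof since $\theta$ need not be $\de\db$-closed.

\begin{lemma}\label{lemma:null}
Let $\theta$ be big, with $\theta\cdot\Gamma\ge0$ for all $\Gamma$. Then only finitely many $\Gamma$ satisfy $\theta\cdot\Gamma=0$, and their intersection matrix is negative definite. If $Y$ is their union and $s_Y$ is a defining section, there is $\chi\in C^\infty(M\setminus Y)$ with
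$$C\log|s_Y|^2-C\le\chi\le C,\qquad\theta+\ddbar\chi\ge c\omega_0.$$
\end{lemma}

\begin{proof}
By Demailly's regularization theorem \cite{De} (see \cite[Theorem 3.2]{DP}), there is $u$ with $\theta+\ddbar u\ge c\omega_0$, locally of the form $\lambda\log\sum|h_a|^2+O(1)$ with $h_a$ holomorphic, and smooth off its set of poles $V$. Let $D=\sum a_\Gamma\Gamma$ be the divisorial part of the poles. Write $\log|s_D|^2=\sum a_\Gamma\log|s_\Gamma|^2$, and let $R_D$ be the corresponding curvature form. Then $u'=u-\log|s_D|^2$ is quasi-psh with only isolated poles, and $\theta-R_D+\ddbar u'\ge c\omega_0$. Restricting to an arbitrary curve $\Gamma$ gives
$$\theta\cdot\Gamma-2\pi D\cdot\Gamma>0.$$
If $\theta\cdot\Gamma=0$ then $D\cdot\Gamma<0$, so $\Gamma$ is a component of $D$. Let $D_0$ be the part of $D$ supported on $Y$. Then $D_0\cdot\Gamma\le D\cdot\Gamma<0$ for every $\Gamma\subset Y$. A symmetric matrix with nonnegative off-diagonal entries which sends a positive vector to a negative one is negative definite. This proves the first assertion.

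For small $\eta>0$, the form $\beta=\theta-\eta R_{D_0}$ has positive integral on every curve in $V$. We claim that $\beta+\ddbar f>0$ near $V$ for some smooth $f$. Let $P$ be the finite set of singular and isolated points of $V$. On the normalization of each curve in $V$, solve a Poisson equation with small point masses over $P$. This gives a function which tends to $-\infty$ over $P$, and which is smooth and strictly $\beta$-psh elsewhere. Near each point of $P$, take its regularized maximum with $C|z|^2-C'$, where $C|z|^2$ is strictly $\beta$-psh on a ball in $M$ and $C'$ is large. The result extends to a smooth function $f$ on $M$, equal to $C|z|^2-C'$ near $P$. The form $\beta+\ddbar f$ is positive near $P$ and on the tangent lines of $V\setminus P$. Adding to $f$ a large multiple of the squared norm of a section defining the union of the curves in $V$ makes this form positive at all points of $V$. This proves the claim.

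Now let $\chi$ be the regularized maximum of $u$ and $f+\eta\log|s_{D_0}|^2-C''$ on a small neighborhood of $V$, and let $\chi=u$ elsewhere. For $C''$ large these definitions match. Near points of $V\setminus Y$, $\chi$ equals the second function and is smooth. The required bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
We construct an admissible sequence by induction. Suppose we have reached $M_j$ and $T_j<T_*$, and that $\theta_{T_j}\cdot\Gamma$ is zero for $\Gamma\subset Z_j$ and positive for all other $\Gamma$. This is true for $j=0$. For the moment put $\theta_t=\theta_{T_j}-(t-T_j)\pi_j^*\Ric(\Omega_j)$ for all $t\ge T_j$, and extend $G_t$ accordingly. Then
\begin{equation}\label{degree}
\theta_t\cdot\Gamma=\theta_{T_j}\cdot\Gamma+2\pi(t-T_j)\,\pi_j^*K_{M_j}\cdot\Gamma.
\end{equation}

On each component of $Z_j$ we can solve $\ddbar f=-\theta_{T_j}$. The dual graph of $Z_j$ has no cycles, so we can adjust the constants to make these functions agree at the nodes. They then extend to a smooth function on $M$, and (A) holds.

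For $t\in[T_j,T_*)$, the form $\theta_t$ is big. Indeed, if $\alpha_t+\ddbar u\ge c\omega_0$, then $\theta_t+\ddbar(u-G_t)\ge c\omega_0$ off $Z_j$, and $u-G_t$ extends by Lemma \ref{lemma:b}(i).

Let $J$ be the interval of $t\in[T_j,T_*)$ such that $\theta_t\cdot\Gamma>0$ for all $\Gamma\not\subset Z_j$. By Lemma \ref{lemma:null}, (B) holds for $t\in J$. Conversely, (B) is an open condition in $t$ which implies these inequalities. So $J=[T_j,T_{j+1})$ for some $T_{j+1}>T_j$. If $T_{j+1}=T_*$ we stop.

Otherwise, Lemma \ref{lemma:null} applies to $\theta_{T_{j+1}}$. Its null curves are the components of $Z_j$ together with at least one other curve. Let $E_1,\dots,E_r\subset M_j$ be the images of the other curves. The divisors $\pi_j^*E_i$ are supported on null curves, so the matrix $(E_i\cdot E_{i'})$ is negative definite. By \eqref{degree}, $K_{M_j}\cdot E_i<0$. The adjunction formula shows that each $E_i$ is a $(-1)$-curve, and $(E_i+E_{i'})^2<0$ shows that they are disjoint. Blowing them down \cite{BHPV} gives $M_{j+1}$, and the inductive hypothesis holds at $T_{j+1}$.

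The second Betti number drops at each step, so the process ends with $T_{k+1}=T_*$. Theorem \ref{theorem:adm} gives the first assertion.

(a) Condition (B) gives $T\ge T_1$. Also $T\le T_*$, and $2\pi T\le\int_E\omega_0$ for every $(-1)$-curve $E$, because $\alpha_t\cdot E=\int_E\omega_0-2\pi t$. Either $T_1=T_*$, or $2\pi T_1=\int_E\omega_0$ for a curve $E$ contracted at $T_1$. This proves (a).

(b) If $M_k$ contains a $(-1)$-curve, then \eqref{degree} is eventually negative on its strict transform, and so $T_*<\infty$. A nonzero section $\xi$ of $K_M^m$ gives $-\Ric(\omega_0)+\frac1m\ddbar\log|\xi|^2\ge0$, and so $T_*=\infty$.

(c) Write $\beta\cdot\beta'=\int_M\beta\wedge\beta'$ for $\de\db$-closed real $(1,1)$ forms. The solutions of \eqref{approx} have $\int\omega^2=(\theta_t+\ve\omega_0)\cdot(\theta_t+\ve\omega_0)$. By Fatou's lemma, $\int_{M\setminus Z_k}\omega(t)^2\le\theta_t\cdot\theta_t$. It therefore suffices to rule out $\theta\cdot\theta>0$, where $\theta=\lim_{t\to T_*}\theta_t$.

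Suppose $\theta\cdot\theta>0$, and let $\omega_G$ be any Gauduchon metric. By Lemma \ref{lemma:b}(ii), $\theta\cdot\omega_0\ge0$ and $\theta\cdot\omega_G\ge0$. By Buchdahl's index theorem \cite[Lemma 4]{Bu}, the pairing is negative semidefinite on the orthogonal complement of $\theta$. Decomposing $\omega_0$ and $\omega_G$, which have positive square, and applying Cauchy-Schwarz on this complement gives
$$(\theta\cdot\theta)(\omega_0\cdot\omega_G)\le2(\theta\cdot\omega_0)(\theta\cdot\omega_G).$$
So there is $c>0$ with $(\theta-c\omega_0)\cdot\omega_G\ge0$ for all $\omega_G$. By Lamari's lemma \cite[Lemme 3.3]{La}, this implies $\theta-c\omega_0+\ddbar u\ge0$ for some quasi-psh $u$. Then $\alpha_{T_*}+\ddbar(u+G_{T_*})\ge c\omega_0$, contradicting the definition of $T_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:torsion}]
Use coordinates $(x,y)$ on $M$ with $z=(x,xy)$. They cover all of $E=\{x=0\}$ except one point. Write $\de\omega_0=dx\wedge dy\wedge(a\,d\ov y+b\,d\ov x)$, and let $\delta_r(z)=rz$ for $r>0$. Since $\de\omega(t)=\de\omega_0$ off $Z_1$, on $\{x\ne0\}$ we have
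$$\de\,\delta_r^*\omega(t)=dx\wedge dy\wedge\big(r\,a(rx,y)\,d\ov y+r^2b(rx,y)\,d\ov x\big).$$
If $|\omega(t)|_{\mathrm{Eucl}}=o(1/|z|)$, then $r^{-1}\delta_r^*\omega(t)\to0$ locally uniformly as $r\to0$. Passing to the limit as currents gives $a(0,y)\equiv0$. If $\omega(t)$ extends continuously to $p$, then in addition $r^{-2}\delta_r^*\omega(t)$ converges to a constant form, which is closed. So $b(0,y)\equiv0$ as well. This proves (a).

For (b), let $\xi$ be a smooth $(1,0)$ form equal to $x\ov y\,dy$ near $(0,0)$, and replace $\omega_0$ by $\omega_0+\eta(\db\xi+\de\ov\xi)$. This changes $a(0,0)$ by $-\eta$, so $a(0,0)\ne0$ for all small $\eta\ne0$. It does not change $\de\db\omega_0$ or the area of any curve. Bigness is an open condition, so for small $\eta$ the new value of $T_*$ still exceeds $T$. By Theorem \ref{theorem:main}(a), $T$ is unchanged. So are the contracted curves, which are the $(-1)$-curves of initial area $2\pi T$. Now apply the first paragraph.
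\end{proof}

\section{Convergence on surfaces of general type}\label{section:gt}

In this section we prove Theorem \ref{theorem:gt}. Here $T_*=\infty$ and $M_k$ is minimal. The canonical model $X$ is obtained by contracting the $(-2)$-curves of $M_k$ to quotient singularities \cite{BHPV}. It carries an orbifold K\"ahler metric with $\Ric(\KE)=-\KE$ \cite{Ko}. Let $Y\supset Z_k$ be the exceptional divisor of $q:M\to X$. It has simple normal crossings. Put $L=1-\log|s_Y|^2\ge1$ and
$$\kappa=-\pi_k^*\Ric(\Omega_k),\qquad w=\log\frac{\KE^2}{\pi_k^*\Omega_k},$$
so that $\KE=\kappa+\ddbar w$ off $Y$. Up to a smooth function on $M$, $w$ is smooth in the orbifold charts of $X$. Orbifold coordinates are H\"older continuous modulo the local group, by the \L ojasiewicz inequality, and so $w\in C^\gamma(M)$. Lemma \ref{lemma:null} gives $\chi_Y$ with poles along $Y$ and $\kappa+\ddbar\chi_Y\ge c\omega_0$.

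\begin{proof}[Proof of Theorem \ref{theorem:gt}]
Write $\sigma=t-T_k$ and $H(\sigma)=2(\sigma\log\sigma-\sigma)$. Then $\theta_t=\theta_{T_k}+\sigma\kappa$ and $\dot\psi=\log(\omega^2/\pi_k^*\Omega_k)$. We claim that for some constant $B$,
\begin{equation}\label{barriers}
\sigma w+H(\sigma)-C\le\psi\le(\sigma+B)w+H(\sigma+B)-B\chi_Y+C.
\end{equation}
For the upper bound, choose $B$ with $\theta_{T_k}<B(\kappa+\ddbar\chi_Y)$. If $\psi$ minus the right side had a maximum with $\sigma>0$, then there $\omega<(\sigma+B)\KE$. This gives $\dot\psi<w+H'(\sigma+B)$, a contradiction.

For the lower bound, take $b$ and $\chi$ for $\theta_{T_k}$ from Lemma \ref{lemma:b} and (B), adding a small multiple of $\log|s_Y|^2$ to $\chi$. At a minimum of $\psi-\sigma w-H(\sigma)-(1-\eta)b-\eta\chi$ with $\sigma>0$ we would have $\omega>\sigma\KE$, again a contradiction. Letting $\eta\to0$ proves \eqref{barriers}.

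For $\sigma\ge2$ put $\ti\omega=\omega/\sigma$ and $\ti\psi=(\psi-H(\sigma))/\sigma$, so that $\ti\omega=\theta_t/\sigma+\ddbar\ti\psi$. By \eqref{barriers} and Lemma \ref{lemma:mean},
\begin{equation}\label{rate}
|\ti\psi-w|\le\frac{C\log\sigma}{\sigma}.
\end{equation}
Consider $u_0=\psi+2\sigma-\sigma\dot\psi=-\sigma^2\frac{\de}{\de\sigma}\ti\psi$. By Lemma \ref{lemma:est}(iii) it is nondecreasing in $\sigma\ge0$. Hence $u_0\ge-C$, and
$$\frac{u_0(\sigma)}{2\sigma}\le\ti\psi(\sigma)-\ti\psi(2\sigma)\le\frac{C\log\sigma}{\sigma}.$$
It follows that $\ti\omega^2=e^{\ti\psi-u_0/\sigma}\pi_k^*\Omega_k$ is uniformly equivalent to $\pi_k^*\Omega_k$. By Lemma \ref{lemma:est}(iv),
\begin{equation}\label{poly}
\log\tr{\omega_0}{\omega}\le C\log\sigma+CL_k.
\end{equation}
Lemma \ref{lemma:transl}, applied to $(\theta_t+\ddbar f_k)/\sigma$ and $\ti\psi-f_k/\sigma$, now gives $\|\ti\psi\|_{C^\gamma}\le C\sigma^K$. Interpolating with \eqref{rate} as in Proposition \ref{prop:holder}, we get a uniform H\"older bound for $\ti\psi$. By Lemma \ref{lemma:li}, the distance functions of $\ti\omega$ are equicontinuous on $M\times M$.

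For the smooth convergence we argue as in \cite{G2}. Let $u=\ti\psi-\chi_Y+C\ge1+cL$. For $\sigma\ge\sigma_0$, with $\sigma_0$ large,
$$\square u=-\frac{u_0}{\sigma^2}-\frac2\sigma+\tr{\omega}{\Big(\kappa+\ddbar\chi_Y+\frac{\theta_{T_k}}{\sigma}\Big)}\ge c\tr{\omega}{\omega_0}-\frac C\sigma.$$
Let $Q$ be as in Lemma \ref{lemma:c2}, with $A$ large. By \eqref{poly}, $Q-\log\sigma$ tends to $-\infty$ along $Y$ and is bounded above at $\sigma_0$. At a later maximum there are two cases. If $\tr{\omega_0}{\omega}<(A+1)u^{3/2}$, then $Q\le C$. Otherwise the lemma gives $\tr{\ti\omega}{\omega_0}\le C$, and so $\tr{\omega_0}{\ti\omega}\le C$ by the volume bound. In either case $Q-\log\sigma\le C$. Hence $\tr{\omega_0}{\ti\omega}\le e^{CL}$ everywhere, and $\ti\omega$ is uniformly equivalent to $\omega_0$ on compact subsets of $M\setminus Y$.

In the time variable $\log\sigma$, the function $\ti\psi$ evolves by $\log(\ti\omega^2/\pi_k^*\Omega_k)-\ti\psi$. The local estimates of Section \ref{section:flow} therefore bound all its derivatives on such sets. With \eqref{rate}, this shows that $\ti\omega\to\KE$ in $C^\infty_{\mathrm{loc}}(M\setminus Y)$.

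Removing the finite set $q(Y)$ does not change distances in $(X,\KE)$. So Lemma \ref{lemma:conv} gives the Gromov-Hausdorff convergence. Since $\sigma/t\to1$, the theorem follows.
\end{proof}

\end{document}
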